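\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{Theorem}{Theorem}[section]
\newtheorem{Proposition}[Theorem]{Proposition}
\newtheorem{Lemma}[Theorem]{Lemma}
\newtheorem{Corollary}[Theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{Definition}[Theorem]{Definition}
\theoremstyle{remark}
\newtheorem{Remark}[Theorem]{Remark}
\numberwithin{equation}{section}
\DeclareMathOperator{\diag}{diag}
\DeclareMathOperator{\sech}{sech}
\DeclareMathOperator{\csch}{csch}
\renewcommand{\le}{\leqslant}
\renewcommand{\ge}{\geqslant}

\begin{document}
\title[Steklov eigenvalues on the annulus and the M\"obius band]{Sharp isoperimetric inequalities for all Steklov eigenvalues on the annulus and the M\"obius band}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We determine, for every $k\ge1$, the supremum of the $k$-th nonzero Steklov eigenvalue over all metrics of unit boundary length on the annulus and on the M\"obius band. It equals $4\pi/T_0+2\pi(k-1)$ on the annulus, where $T_0\tanh T_0=1$, and $2\sqrt3\,\pi+2\pi(k-1)$ on the M\"obius band. For $k\ge2$ no smooth metric attains it, and it is approached by attaching $k-1$ disks to the critical catenoid or to the critical M\"obius band. Such a result was previously available for the disk (Hersch--Payne--Schiffer, 1975; Girouard--Polterovich, 2010), and for the two surfaces above when $k=1$ (Fraser--Schoen, 2016). Our argument includes the case $k=1$ and needs no existence or regularity theory for maximizers. We compare two copies of the Dirichlet-to-Neumann operator with a first order system, from which an arbitrary boundary density can be removed by a gauge transformation, and count test functions with the Toeplitz index theorem.
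\end{abstract}
\maketitle

\section{Introduction and main results}

Let $(M,g)$ be a compact connected surface with nonempty boundary and a smooth Riemannian metric. The Steklov problem
$$
\Delta u=0\ \text{ in }M,\qquad \partial_nu=\sigma u\ \text{ on }\partial M,
$$
has a discrete spectrum, which we list with multiplicities as
$$
0=\sigma_0(M,g)<\sigma_1(M,g)\le\sigma_2(M,g)\le\dots
$$
Multiplying by the length $L(\partial M,g)$ of the boundary gives the scale invariant quantities
$$
\bar\sigma_k(M,g)=\sigma_k(M,g)\,L(\partial M,g).
$$
The isoperimetric problem for the Steklov eigenvalues asks for
$$
\Sigma_k(M)=\sup_g\bar\sigma_k(M,g),
$$
and for the {\em maximal} metrics, that is, those which attain this supremum.

For closed surfaces, the analogous problem for the Laplacian was solved on the sphere by Karpukhin, Nadirashvili, Penskoi and Polterovich \cite{KNPP}: the supremum of the $k$-th eigenvalue at unit area is $8\pi k$. They point out the parallel with the identity $\Sigma_k(\mathbb D)=2\pi k$ for the disk. In both cases the optimum consists of $k$ copies of the optimum for the first eigenvalue. On a surface with nontrivial topology one expects a single piece to carry the topology, with $k-1$ spheres or disks attached to it. We prove this for both surfaces with boundary whose Euler characteristic is zero.

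Let $\mathbb A$ be the annulus and $\mathbb M$ the M\"obius band, and let $T_0=1.1996\ldots$ be the positive solution of $T_0\tanh T_0=1$.

\begin{Theorem}\label{main}
For every $k\ge1$ and every smooth metric $g$ on the surface in question,
\begin{align}
\bar\sigma_k(\mathbb A,g)&\le\frac{4\pi}{T_0}+2\pi(k-1),\label{mainA}\\
\bar\sigma_k(\mathbb M,g)&\le2\sqrt3\,\pi+2\pi(k-1).\label{mainM}
\end{align}
For $k=1$, equality holds for the critical catenoid and the critical M\"obius band, respectively. For $k\ge2$ both inequalities are strict, and both become equalities in the limit along metrics degenerating to the critical surface with $k-1$ identical disks attached.
\end{Theorem}

Thus $\Sigma_k(\mathbb A)$ and $\Sigma_k(\mathbb M)$ are the right-hand sides of \eqref{mainA} and \eqref{mainM}, and there are no maximal metrics for $k\ge2$. The case $k=1$ is a theorem of Fraser and Schoen \cite{FS16}, of which we obtain an independent proof. To the best of our knowledge, the upper bounds are new for every $k\ge2$, and $\mathbb A$ and $\mathbb M$ are the first surfaces other than the disk for which the whole sequence $\Sigma_k$ is known.

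The coordinate functions of a free boundary minimal surface in the unit ball are Steklov eigenfunctions with eigenvalue $1$, and the length of its boundary is twice its area (see \cite{FS16}). Theorem~\ref{main} therefore bounds the area by the spectral index, much as Ejiri's inequality, the main tool of \cite{KNPP}, does for minimal spheres.

\begin{Corollary}
Suppose that an immersed free boundary minimal surface in the unit ball of $\mathbb R^n$ has exactly $k$ Steklov eigenvalues in $[0,1)$. Its area is at most $2\pi/T_0+\pi(k-1)$ if it is an annulus, and at most $\sqrt3\,\pi+\pi(k-1)$ if it is a M\"obius band.
\end{Corollary}

\begin{Remark}
Inequality \eqref{mainA} is the boundary counterpart of the conjecture of Kao, Lai and Osting \cite{KLO}, which predicts the value $8\pi^2/\sqrt3+8\pi(k-1)$ for the Laplacian on the torus. We do not prove that conjecture. Our method uses in an essential way that the unknown density lives on a curve.
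\end{Remark}

\subsection*{Organization of the paper}
Section~\ref{sec:overview} reviews earlier work. In Section~\ref{sec:dtn} the problem is restated as a count of negative eigenvalues of an operator on the circle. Section~\ref{sec:index} contains the main new ingredient, which reduces this count to inequalities between matrices of size at most four that do not involve the boundary density. These inequalities are established in Section~\ref{sec:data}, apart from one elementary estimate, which is proved in Appendix~\ref{app}. Theorem~\ref{main} is proved in Section~\ref{sec:proof}.

\section{Isoperimetric inequalities for Steklov eigenvalues on surfaces}\label{sec:overview}

We recall the results closest to ours and refer to \cite{CGGS} for a survey. Weinstock \cite{W} proved that $\Sigma_1(\mathbb D)=2\pi$. Hersch, Payne and Schiffer \cite{HPS} showed that $\bar\sigma_k\le2\pi k$ on the disk, and Girouard and Polterovich \cite{GP10} showed that this bound is sharp for all $k$. On an orientable surface of genus $\gamma$ with $b$ boundary components one has $\bar\sigma_k\le2\pi k(\gamma+b)$ by \cite{GP12}, and $\bar\sigma_k\le2\pi(k+\gamma+b-1)$ by a result of Karpukhin \cite{K17}. On the annulus the latter bound is $2\pi(k+1)$.

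Fraser and Schoen \cite{FS16} proved that $\Sigma_1(\mathbb A)=4\pi/T_0$ and $\Sigma_1(\mathbb M)=2\sqrt3\,\pi$. They first construct a maximal metric, which comes from a free boundary minimal surface, and then classify the surfaces that can occur. The maximizers for higher eigenvalues among rotationally symmetric metrics were studied by Fan, Tam and Yu \cite{FTY} and by Fraser and Sargent \cite{FSa}. It was shown in \cite{FS20} that for $k\ge2$ the supremum over all metrics is strictly larger. Petrides \cite{P19} proved that a maximal metric exists provided that $\Sigma_k$ exceeds the values obtained by degeneration.

For closed surfaces, all the suprema are known on the sphere \cite{KNPP} and on the projective plane \cite{K21}. Both proofs rest on the special structure of harmonic maps from the two-sphere. On the torus, the case $k=2$ of the conjecture of \cite{KLO} is the subject of the recent preprint \cite{Pig}.

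The sharpness of our bounds will follow from the next result.

\begin{Theorem}[Fraser and Schoen \cite{FS20}]\label{gluing}
Let $M_1,\dots,M_s$ be compact Riemannian surfaces with nonempty boundary. Their boundary connected sum carries smooth metrics $g_\varepsilon$ whose boundary lengths and Steklov eigenvalues $\sigma_j$, $j\ge0$, converge as $\varepsilon\to0$ to those of the disjoint union $M_1\sqcup\dots\sqcup M_s$.
\end{Theorem}

Our proof has several antecedents. Straightening the boundary density by a primitive goes back to \cite{HPS}. The same gauge transformation is familiar from the Lax operator of the Benjamin--Ono equation, see \cite{GK}. Fournais, Frank, Goffeng, Kachmar and Sundqvist \cite{FFGKS} count negative eigenvalues of Pauli operators by splitting the quadratic form into a $\bar\partial$-part and a boundary term and applying an index theorem; Corollary~\ref{basic} below is an estimate of that kind. Obtaining eigenvalue bounds from the index of a twisted vector-valued problem is an idea of Vafa and Witten \cite{VW}. What we add is a comparison system whose chirality rotates along the boundary. This is what produces the sharp constants.

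\section{The Dirichlet-to-Neumann operator}\label{sec:dtn}

For $T>0$ consider the flat surfaces
$$
\mathbb A_T=[-T,T]\times\mathbb R/2\pi\mathbb Z,\qquad
\mathbb M_T=\mathbb A_T/\{(t,\theta)\sim(-t,\theta+\pi)\}.
$$
Every smooth metric on $\mathbb A$ or $\mathbb M$ is conformal to one of these, by a diffeomorphism that is smooth up to the boundary. The boundary consists of $b$ circles parametrized by $\theta\in\mathbb R/2\pi\mathbb Z$. Here $b=2$ for the annulus, whose circles $t=\pm T$ we label by $\pm$, and $b=1$ for the M\"obius band. We regard a function on the boundary as a $\mathbb C^b$-valued function of $\theta$, and a density $w=(w_i)$ as a diagonal matrix. All $L^2$ products are taken with respect to $d\theta/2\pi$.

The Dirichlet-to-Neumann operator acts on the $l$-th Fourier coefficient by a real symmetric $b\times b$ matrix $\Lambda_l=\Lambda_{-l}$. On $\mathbb M_T$ we have, for $l\ge0$,
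\begin{equation}\label{dtnM}
\Lambda_l=l\tanh lT\quad(l\text{ even}),\qquad
\Lambda_l=l\coth lT\quad(l\text{ odd}).
\end{equation}
To treat $\mathbb A_T$, put $e=(1,1)/\sqrt2$, $e'=(1,-1)/\sqrt2$ and
$$
K(x)=\tanh x\;ee^*+\coth x\;e'e'^*=
\begin{pmatrix}\coth2x&-\csch2x\\-\csch2x&\coth2x\end{pmatrix}.
$$
Then
\begin{equation}\label{dtnA}
\Lambda_0=\frac1T\,e'e'^*,\qquad\Lambda_l=lK(lT)\quad(l\ge1).
\end{equation}
On both surfaces $\Lambda_l=|l|+O(1)$ as $|l|\to\infty$.

For a smooth real density $w$, define a form on $H^{1/2}$ and the means of $w$ by
$$
Q_w(f)=\sum_{l\in\mathbb Z}\langle\Lambda_l\hat f(l),\hat f(l)\rangle-\langle wf,f\rangle,
\qquad W_i=\frac1{2\pi}\int_0^{2\pi}w_i\,d\theta.
$$
Let $N(w)$ be the number of negative eigenvalues of $Q_w$. Suppose that a metric $g$ has boundary length element $\rho\,d\theta$, and take $w=\sigma_k(M,g)\rho$. By conformal invariance of the Dirichlet integral, $N(w)$ is the number of Steklov eigenvalues strictly below $\sigma_k$. Hence
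\begin{equation}\label{reduction}
N(w)\le k,\qquad 2\pi\sum_iW_i=\bar\sigma_k(M,g).
\end{equation}
Our task is thus to bound $N(w)$ from below in terms of the numbers $W_i$.

The critical catenoid corresponds to $\mathbb A_{T_0}$ with $\rho=1$, where $\sigma_1=\tanh T_0=1/T_0$ and $L=4\pi$. The critical M\"obius band corresponds to $\mathbb M_T$ with $\tanh T=1/\sqrt3$ and $\rho=1$, where $\sigma_1=\coth T=2\tanh2T=\sqrt3$ and $L=2\pi$.

\section{Comparison systems and the Toeplitz index}\label{sec:index}

\begin{Definition}
A {\em comparison system} is a triple $(C,S,a)$ of real diagonal $b\times b$ matrices with $C^2+S^2=I$. Its {\em blocks} are the $2b\times2b$ matrices
\begin{equation}\label{block}
B_l=\begin{pmatrix}
\Lambda_l-\nu C-a+\frac12&-\nu S\\[2pt]
-\nu S&\Lambda_{l+1}+\nu C-a+\frac12
\end{pmatrix},\qquad\nu=l+\tfrac12,\quad l\ge0.
\end{equation}
The system is {\em admissible} if each $B_l$ is nonpositive on some subspace of dimension $b$. It is {\em strictly admissible away from $l_0$} if, in addition, each $B_l$ with $l\ne l_0$ is negative definite on some subspace of dimension $b$.
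\end{Definition}

Admissibility depends on the conformal class but not on the density.

\begin{Theorem}\label{count}
Let $(C,S,a)$ be admissible, let $w$ be a smooth density, and let $p_1,\dots,p_b$ be integers such that
\begin{equation}\label{pcond}
W_i\ge p_i-1+a_i,\qquad i=1,\dots,b.
\end{equation}
\begin{itemize}
\item[(i)] If all the inequalities \eqref{pcond} are strict, then $N(w)\ge\sum_ip_i$.
\item[(ii)] Suppose that the system is strictly admissible away from $l_0$ and that all $p_i\ge1$. Then either $N(w)\ge\sum_ip_i$, or for every $i$ we have $p_i=l_0+1$ and $w_i\equiv l_0+a_i$.
\end{itemize}
\end{Theorem}

We use the classical index theorem for Toeplitz operators, see \cite{BS}. If $\varphi$ is a smooth nowhere vanishing function on the circle, then the compression of multiplication by $\varphi$ to the span of the positive Fourier modes is Fredholm, and its index is minus the winding number of $\varphi$. This holds in every Sobolev space, because $\varphi$ commutes with the projection onto the positive modes up to a smoothing operator.

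\begin{proof}
{\em Step 1: doubling the form.} To a pair $f_1,f_2\in H^{1/2}$ we associate the antiperiodic $\mathbb C^{2b}$-valued function
$$
h=(e^{i\theta/2}f_1,\ e^{-i\theta/2}f_2)=\sum_{\nu\in\mathbb Z+1/2}h_\nu e^{i\nu\theta},
$$
and we put $\mathcal Q(h)=Q_w(f_1)+Q_w(f_2)$. The form $\mathcal Q$ has exactly $2N(w)$ negative eigenvalues. Let
$$
D=-i\frac d{d\theta},\qquad
\Gamma=\begin{pmatrix}C&S\\S&-C\end{pmatrix},\qquad m=a-\tfrac12.
$$
Diagonal $b\times b$ matrices, such as $m$ and $w$, act on both halves of $h$, and they commute with $\Gamma$. The matrix $\Gamma$ is a direct sum of $2\times2$ reflections, one for each boundary circle. We have
\begin{equation}\label{split}
\mathcal Q(h)=\sum_\nu\langle\mathcal B_\nu h_\nu,h_\nu\rangle+\langle(\Gamma D+m-w)h,h\rangle,
\end{equation}
where
$$
\mathcal B_\nu=(\Lambda_{\nu-1/2}\oplus\Lambda_{\nu+1/2})-\nu\Gamma-m.
$$
For $\nu=l+\frac12>0$ we have $\mathcal B_\nu=B_l$, and $\mathcal B_{-\nu}$ is conjugate to $B_l$ by the unitary map $(x,y)\mapsto(y,-x)$. So for each $\nu$ we may choose a $b$-dimensional subspace $X_\nu\subset\mathbb C^{2b}$ on which $\mathcal B_\nu\le0$. In case (ii) we choose it so that $\mathcal B_\nu$ is negative definite on $X_\nu$ whenever $|\nu|\ne l_0+\frac12$. Put
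$$
X=\{h\in H^{1/2}:\ h_\nu\in X_\nu\text{ for all }\nu\}.
$$
The first term in \eqref{split} is nonpositive on $X$.

\smallskip
{\em Step 2: removing the density.} Choose real functions $\Theta_i$ with
$$
\Theta_i'=w_i-W_i+p_i.
$$
Then $e^{i\Theta_i}$ is periodic, with winding number $p_i$. Hence $U=\exp(i\Theta\Gamma)$, where $\Theta=\diag(\Theta_i)$, is a smooth periodic unitary matrix commuting with $\Gamma$. Since $\Gamma^2=I$,
\begin{equation}\label{gauge}
U^{-1}(\Gamma D+m-w)U=\Gamma D+m-W+p=(\Gamma D+\tfrac12)-(W-p+1-a).
\end{equation}
The spectrum of $\Gamma D$ on antiperiodic functions is $\mathbb Z+\frac12$. Let $\Pi$ be the projection onto its positive spectral subspace $\mathcal H_+$. On $\ker\Pi$ we have $\Gamma D+\frac12\le0$. By \eqref{pcond} and \eqref{gauge}, the second term in \eqref{split} is therefore nonpositive on $U\ker\Pi$. We conclude that $\mathcal Q\le0$ on
$$
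Z=X\cap U\ker\Pi=\ker\bigl(\Pi U^{-1}|_X\bigr).
$$

\smallskip
{\em Step 3: the dimension of $Z$.} On the mode $\nu$, the operator $\Pi$ is the projection $\Pi_\nu$ of rank $b$ onto the positive eigenspace of $\nu\Gamma$. As $\Lambda_l=|l|+O(1)$, we have $\mathcal B_\nu=2|\nu|(I-\Pi_\nu)+O(1)$. Consequently
$$
|(I-\Pi_\nu)x|\le\mathrm{const}\cdot|\nu|^{-1/2}|x|,\qquad x\in X_\nu.
$$
It follows that $(I-\Pi)|_X$ is compact on $H^{1/2}$. It also follows that $\Pi|_X\colon X\to\mathcal H_+$ is Fredholm of index zero: on each mode it acts between spaces of the same dimension $b$, and for large $|\nu|$ it has a uniformly bounded inverse. Thus $\Pi U^{-1}|_X\colon X\to\mathcal H_+$ is Fredholm, with the same index as the operator $\Pi U^{-1}\Pi$ on $\mathcal H_+$.

Diagonalizing $\Gamma$ splits the latter into $2b$ scalar Toeplitz operators. The $i$-th circle contributes one with symbol $e^{-i\Theta_i}$ acting on the positive modes, and one with symbol $e^{i\Theta_i}$ acting on the negative modes. Each has index $p_i$. Therefore
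\begin{equation}\label{dimZ}
\dim Z\ge2\sum_ip_i.
\end{equation}
If the inequalities \eqref{pcond} are strict, then $\mathcal Q$ is negative definite on $Z$ by \eqref{gauge}. This proves (i).

\smallskip
{\em Step 4: the borderline case.} In the setting of (ii), suppose that $N(w)<\sum p_i$. By \eqref{dimZ}, some nonzero $h\in Z$ is orthogonal to all negative eigenfunctions of $\mathcal Q$. Since $\mathcal Q(h)\le0$, the function $h$ lies in the kernel of $\mathcal Q$, and both terms in \eqref{split} vanish.

The harmonic extensions of $f_1$ and $f_2$ satisfy $\partial_nf_j=wf_j$. If $h$ vanished on one boundary circle, they would have zero Cauchy data there and would vanish identically. So $h$ is nonzero on every circle.

Vanishing of the first term in \eqref{split} means that $h$ contains only the frequencies $\pm\nu_0$, where $\nu_0=l_0+\frac12$. By \eqref{gauge}, vanishing of the second term means that all the inequalities \eqref{pcond} are equalities and that $\Gamma D\,U^{-1}h=-\frac12U^{-1}h$. On the $i$-th circle this gives
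$$
h=\alpha\,e^{i(\Theta_i-\theta/2)}\epsilon_++\beta\,e^{-i(\Theta_i-\theta/2)}\epsilon_-,\qquad(\alpha,\beta)\ne0,
$$
where $\epsilon_\pm$ are the eigenvectors of the corresponding reflection. Hence the unimodular function $e^{i(\Theta_i-\theta/2)}$ is a linear combination of $e^{i\nu_0\theta}$ and $e^{-i\nu_0\theta}$, and so it is a multiple of one of them. Thus $\Theta_i'\equiv\frac12\pm\nu_0$. It follows that $w_i$ is constant and, since $p_i\ge1$, that $p_i=l_0+1$. Equality in \eqref{pcond} now gives $w_i\equiv l_0+a_i$.
\end{proof}

\begin{Corollary}\label{basic}
On $\mathbb A_T$ one has $N(w)\ge\lceil W_+\rceil+\lceil W_-\rceil-1$.
\end{Corollary}

\begin{proof}
Take $C=\diag(1,-1)$, $S=0$ and $a=\diag(0,1)$. Then
$$
B_l=(\Lambda_l-lC)\oplus(\Lambda_{l+1}+(l+1)C).
$$
The first summand annihilates the vector $(e^{lT},e^{-lT})$ of boundary values of $e^{lt}$. The second annihilates the vector of boundary values of $e^{-(l+1)t}$. So the system is admissible, and Theorem~\ref{count}(i) applies with $p_+=\lceil W_+\rceil$ and $p_-=\lceil W_-\rceil-1$.
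\end{proof}

\section{Admissible systems on the M\"obius band and the annulus}\label{sec:data}

Two kinds of comparison systems will suffice. The first is $C=I$, $S=0$. Its blocks are block diagonal, with upper left entry
\begin{equation}\label{first}
\Lambda_l-l-a.
\end{equation}
In this case we shall use that
\begin{equation}\label{mu}
l\coth lT-l=\frac{2l}{e^{2lT}-1}\ \text{ is strictly decreasing in $l\ge1$ and less than }\frac1T.
\end{equation}

The second kind is modelled on the unit normal $(\sech t,-\tanh t)$ to the catenary. Given a diagonal matrix $R$ with entries in $(0,1)$, we take
\begin{equation}\label{second}
C=-R,\qquad S^2=I-R^2,\qquad a=\tfrac12(I+R),
\end{equation}
with the signs in $S$ to be chosen. Then \eqref{block} becomes
\begin{equation}\label{secondblock}
B_l=\begin{pmatrix}\Lambda_l+lR&-\nu S\\-\nu S&\Lambda_{l+1}-(l+1)R\end{pmatrix},
\qquad\nu^2=l(l+1)+\tfrac14.
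\end{equation}

\begin{Proposition}\label{dataM}
For every $T>0$ there is a comparison system on $\mathbb M_T$ with $a\le\sqrt3-1$ which is strictly admissible away from $l_0=1$.
\end{Proposition}

\begin{proof}
Let $\tau=\tanh T$. If $\tau\ge1/\sqrt3$, take the system of the first kind with $a=\sqrt3-1$. For even $l$ the number \eqref{first} is negative. For odd $l$ it is at most $\coth T-\sqrt3\le0$ by \eqref{mu}, and it is negative when $l\ge3$.

Let now $\tau<1/\sqrt3$. Put $r_0=2\sqrt3-3$, and take the system \eqref{second} with $R=r=\min(\tau,r_0)$. Then $a\le(1+r_0)/2=\sqrt3-1$. It suffices to show that $\det B_l<0$ for all $l$. From \eqref{dtnM} and \eqref{secondblock},
$$
\det B_l=l(l+1)\,d_l\,(\sinh T-r\cosh T)-\frac{1-r^2}4,
$$
where
$$
d_l=\frac1{\sinh lT\,\cosh(l+1)T}\quad(l\text{ odd}),\qquad
d_l=\frac{-1}{\cosh lT\,\sinh(l+1)T}\quad(l\text{ even}).
$$
The determinant is negative if $r=\tau$, and also if $l$ is even, because $r\le\tau$.

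There remains the case of odd $l$ with $r=r_0<\tau$. Here $T>1/2$, since $\tanh\frac12<0.463<r_0$. The quantity $l/\sinh lT$ decreases in $l$, and
$$
\frac{\cosh(l+3)T}{\cosh(l+1)T}\ge\frac{\cosh4T}{\cosh2T}\ge\frac{\cosh2}{\cosh1}>2\ge\frac{l+3}{l+1}.
$$
So $l(l+1)d_l$ decreases along the odd integers, and we need only consider $l=1$. The inequality $\det B_1<0$ reads
$$
\Bigl(1-\frac{r_0}\tau\Bigr)\frac{1-\tau^2}{1+\tau^2}<\frac{1-r_0^2}8.
$$
At $\tau=1/\sqrt3$ both sides equal $(3\sqrt3-5)/2$. The logarithmic derivative of the left-hand side is
$$
\frac{r_0}{\tau(\tau-r_0)}-\frac{4\tau}{1-\tau^4}.
$$
It decreases on $(r_0,1/\sqrt3\,]$ and equals $9/2$ at the right endpoint. The left-hand side is therefore strictly increasing on this interval, and the inequality follows.
\end{proof}

On the annulus, the two boundary circles may carry different masses. We therefore need a one-parameter family of systems in each conformal class.

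\begin{Proposition}\label{dataA}
Let $T>0$, and let $\alpha_\pm\le1$ satisfy $\alpha_++\alpha_-=2/T_0$. There is a comparison system on $\mathbb A_T$ with $a_\pm\le\alpha_\pm$ which is strictly admissible away from $l_0=0$.
\end{Proposition}

\begin{proof}
Note that $\alpha_\pm\ge2/T_0-1>1/2$.

\smallskip
{\em Case 1: $1/\alpha_++1/\alpha_-\le2T$.} Take the system of the first kind with $a_\pm=\alpha_\pm$. The assumption says that $\langle a^{-1}e',e'\rangle\le T$, which is equivalent to $T^{-1}e'e'^*\le a$. By \eqref{dtnA} and \eqref{mu}, we have $\Lambda_l-l\le\mu_le'e'^*$ with $\mu_0=1/T$ and $0<\mu_l<1/T$ for $l\ge1$. So the $2\times2$ matrix \eqref{first} is nonpositive for $l=0$ and negative definite for $l\ge1$.

\smallskip
In the remaining cases we use the system \eqref{second} with
$$
R=\diag(\tanh s_+,\tanh s_-),\qquad S=\diag(\sech s_+,-\sech s_-),
$$
for suitable $s_\pm\in(0,\infty)$. We first compute its blocks. Put
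$$
s=\tfrac12(s_++s_-),\qquad v=(\cosh s_+,\cosh s_-).
$$
The addition formulas give, for $x>0$,
\begin{equation}\label{det}
\det(K(x)\pm R)=\frac{\sinh(2x\pm2s)}{\cosh s_+\cosh s_-\,\sinh2x}.
\end{equation}
Inverting the positive definite matrix $K(x)+R$, we find
\begin{equation}\label{shift}
S\,(K(x)+R)^{-1}S=K(x+s)-R.
\end{equation}
Indeed, on the left the off-diagonal entries are $-\csch(2x+2s)$, and the diagonal entries are
$$
\frac{\cosh(2x+s_\mp)}{\cosh s_\pm\,\sinh(2x+2s)}=\coth(2x+2s)-\tanh s_\pm.
$$
In particular, $K(x)-R$ is positive definite for $x>s$. Moreover,
\begin{equation}\label{kernel}
(K(s)-R)v=0,
\end{equation}
because $K(s)$ maps the boundary values of $\cosh t$ on $[-s_-,s_+]$ to its outward derivatives.

For $l\ge1$, the upper left entry of \eqref{secondblock} is positive definite. By \eqref{shift}, its Schur complement multiplied by $4l$ is
\begin{equation}\label{schur}
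4l(l+1)\bigl(K(lT+T)-K(lT+s)\bigr)-\bigl(K(lT+s)-R\bigr).
\end{equation}
If this matrix is negative definite, then $B_l$ is negative definite on a plane.

For $l=0$, consider the vectors $\xi=(e,0)$ and $\eta=(Te'/\sqrt2,\,v)$. Since $\Lambda_0e=0$ and $Sv=\sqrt2\,e'$, we have
$$
\langle B_0\xi,\xi\rangle=\langle B_0\xi,\eta\rangle=0,\qquad
\langle B_0\eta,\eta\rangle=\langle(K(T)-R)v,v\rangle-\frac T2.
$$
So $B_0$ is nonpositive on a plane provided that
\begin{equation}\label{zero}
\langle(K(T)-R)v,v\rangle\le\frac T2.
\end{equation}

Now define $t_\pm\in(0,\infty]$ by $\tanh t_\pm=2\alpha_\pm-1$. Any choice $s_\pm\le t_\pm$ ensures that $a_\pm\le\alpha_\pm$.

\smallskip
{\em Case 2: $t_++t_-\ge2T$.} Choose $s_\pm\le t_\pm$ with $s=T$. Then \eqref{schur} equals $-(K(lT+s)-R)$, which is negative definite. The left-hand side of \eqref{zero} vanishes by \eqref{kernel}.

\smallskip
{\em Case 3: $t_++t_-<2T<1/\alpha_++1/\alpha_-$.} Choose $s_\pm=t_\pm$. The negativity of \eqref{schur} and inequality \eqref{zero} are then the content of Lemma~\ref{estimate} in the Appendix.
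\end{proof}

\section{Proof of Theorem~\ref{main}}\label{sec:proof}

Fix $k\ge1$ and a metric $g$. Let $w=\sigma_k\rho$, so that \eqref{reduction} holds.

Consider first the M\"obius band, and suppose that $W\ge k-1+\sqrt3$. Take the system given by Proposition~\ref{dataM}, and let $p=k+1$. Then \eqref{pcond} holds, whereas $N(w)\le k<p$. By Theorem~\ref{count}(ii), we have $p=2$ and $W=1+a\le\sqrt3$. Hence $k=1$ and $W=\sqrt3$. This proves \eqref{mainM}, with strict inequality for $k\ge2$.

Consider next the annulus, and suppose that
\begin{equation}\label{assume}
W_++W_-\ge k-1+\frac2{T_0}.
\end{equation}
Put $p_\pm=\lceil W_\pm\rceil\ge1$. The right-hand side of \eqref{assume} exceeds $k$, so $p_++p_-\ge k+1$. Corollary~\ref{basic} and $N(w)\le k$ give the opposite inequality. Thus $p_++p_-=k+1$.

The numbers $W_\pm-p_\pm+1$ are at most $1$, and their sum is at least $2/T_0$ by \eqref{assume}. We can therefore choose
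$$
\alpha_\pm\le W_\pm-p_\pm+1\quad\text{with}\quad\alpha_++\alpha_-=\frac2{T_0}.
$$
The system given by Proposition~\ref{dataA} then satisfies \eqref{pcond}, whereas $N(w)<p_++p_-$. By Theorem~\ref{count}(ii), we have $p_\pm=1$ and $W_\pm=a_\pm\le\alpha_\pm$. Hence $k=1$ and \eqref{assume} is an equality. This proves \eqref{mainA}, with strict inequality for $k\ge2$.

It remains to check sharpness. Equality for $k=1$ was noted at the end of Section~\ref{sec:dtn}. For $k\ge2$, scale the critical catenoid or the critical M\"obius band so that $\sigma_1=1$, and take its disjoint union with $k-1$ unit disks. This union has $k$ components and no eigenvalue in $(0,1)$, so its eigenvalue $\sigma_k$ equals $1$. Its boundary length is the right-hand side of \eqref{mainA} or \eqref{mainM}, respectively. A boundary connected sum with disks does not change the topology, so Theorem~\ref{gluing} supplies the required metrics. \qed

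\appendix
\section{The estimate for intermediate moduli}\label{app}

We keep the notation of the proof of Proposition~\ref{dataA}, and put
$$
r=\frac2{T_0}-1=\tanh T_1,\qquad u_0=T_0-T_1.
$$
Since $1.2\tanh1.2>1$ and $\tanh0.8<2/3$, we have
\begin{equation}\label{numbers}
1<T_0<1.2,\qquad r>\tfrac23,\qquad T_1>0.8,\qquad u_0<0.4.
\end{equation}

\begin{Lemma}\label{estimate}
Let $s_\pm>0$ and $a_\pm=(1+\tanh s_\pm)/2$. Suppose that $a_++a_-=2/T_0$ and
$$
s<T<\frac12\Bigl(\frac1{a_+}+\frac1{a_-}\Bigr).
$$
Then \eqref{zero} holds, and the matrix \eqref{schur} is negative definite for all $l\ge1$.
\end{Lemma}

\begin{proof}
Write $s_\pm=s\pm\delta$ and $u=T-s>0$. The mean of $\tanh s_+$ and $\tanh s_-$ is $r$. This gives $s\ge T_1$, by concavity of $\tanh$ on $(0,\infty)$, and also
\begin{equation}\label{product}
\frac{\sinh2s}{2r}=\cosh s_+\cosh s_-=\cosh^2\delta+\sinh^2s=\sinh^2\delta+\cosh^2s.
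\end{equation}

\smallskip
{\em I. The range of the parameters.} From $1/a_\pm=1+e^{-2s_\pm}$ and \eqref{product},
$$
T<1+e^{-2s}\cosh2\delta=\frac{1+r}{2r}\,(1-e^{-4s}).
$$
As a function of $s$, the right-hand side is less than $5/4$, and it equals $T_0$ at $s=T_1$. For $s\ge T_1$ its derivative is less than $5e^{-3.2}<1$. Therefore
\begin{equation}\label{range}
T_1<T<\tfrac54,\qquad0<u\le\min(u_0,\,T-T_1).
\end{equation}

\smallskip
{\em II. The block $l=0$.} We have
$$
\langle v,e\rangle^2=2\cosh^2s\cosh^2\delta,\qquad\langle v,e'\rangle^2=2\sinh^2s\sinh^2\delta.
$$
Using \eqref{kernel}, and then eliminating $\delta$ by \eqref{product}, we obtain
\begin{align*}
\langle(K(T)-R)v,v\rangle&=\langle(K(T)-K(s))v,v\rangle\\
&=2\sinh u\left(\frac{\cosh s\cosh^2\delta}{\cosh T}-\frac{\sinh s\sinh^2\delta}{\sinh T}\right)\\
&=2\sinh u\,\frac{\sinh2s}{\sinh2T}\,\frac{\sinh u+r\cosh u}r.
\end{align*}
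So \eqref{zero} is equivalent to $H(T,u)\le1$, where
$$
H(T,u)=\frac{4\sinh(2T-2u)\,\sinh u\,\sinh(u+T_1)}{T\,\sinh2T\,\sinh T_1}.
$$
Throughout the region \eqref{range} we have $2\coth(2T-2u)<2\coth1.6<2.2$. Hence
$$
\partial_u\log H=\coth u+\coth(u+T_1)-2\coth(2T-2u)>2.5+1-2.2>0,
$$
and it is enough to consider the largest allowed value of $u$.

For $T\le T_0$ this value is $T-T_1$, and
$$
H(T,T-T_1)=\frac{4(\tanh T-r)}{(1-r^2)\,T}.
$$
The derivative of this function has the sign of $T\sech^2T-\tanh T+r$, which decreases in $T$ and equals $T_0-1>0$ at $T_0$. Thus
$$
H(T,T-T_1)\le H(T_0,u_0)=1,
$$
where the last equality follows from $\tanh T_0=1/T_0$ and $r=2/T_0-1$.

For $T_0\le T<5/4$ the largest value of $u$ is $u_0$, and
$$
\partial_T\log H(T,u_0)=2\coth(2T-2u_0)-2\coth2T-\frac1T<2.2-2-0.8<0.
$$
So $H(T,u_0)\le H(T_0,u_0)=1$ in this range as well.

\smallskip
{\em III. The blocks $l\ge1$.} Put $x=lT+s\ge2T_1$ and $P=K(x)-R$, which is positive definite. Since $\coth$ is decreasing,
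$$
K(x+u)-K(x)\le\bigl(\tanh(x+u)-\tanh x\bigr)\,ee^*.
$$
Hence \eqref{schur} is negative definite as soon as the number
$$
q=4l(l+1)\bigl(\tanh(x+u)-\tanh x\bigr)\,\langle P^{-1}e,e\rangle
$$
is less than $1$. Now $\langle P^{-1}e,e\rangle=(\coth x-r)/\det P$, so \eqref{det} and \eqref{product} give
$$
q=\frac{4l(l+1)\sinh u\,\sinh2s}{r\,\sinh2lT}\cdot\frac{\cosh x-r\sinh x}{\cosh(x+u)}.
$$
The last factor is at most
$$
1-r\tanh2T_1=\frac{1-r^2}{1+r^2}<\frac5{13}.
$$
Since $e^{2T}>3\ge(l+2)/l$, the sequence $l(l+1)/\sinh2lT$ is decreasing, so it is at most $2/\sinh2T$. Finally,
$$
\sinh u\,\frac{\sinh2s}{\sinh2T}\le e^{-2u}\sinh u\le\frac1{3\sqrt3}.
$$
Together with $r>2/3$, these bounds yield
$$
q<8\cdot\frac32\cdot\frac1{3\sqrt3}\cdot\frac5{13}=\frac{20}{13\sqrt3}<1.\qedhere
$$
\end{proof}

\end{document}
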